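\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[sort,numbers]{natbib}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}

\begin{document}

\title[Trace-class smoothing for learning deep networks]{Trace-class Gaussian smoothing for agnostic learning of deep neural networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that a deep neural network with bounded weights can be learnt, under an arbitrary data distribution, in essentially the time needed for a single neuron. Let $M$ be the product of the Frobenius norms of the layers divided by the required accuracy. We prove that every network with $1$-Lipschitz activations on the unit ball of $\R^d$ is approximated uniformly, to that accuracy, by a polynomial of degree $M\exp(O((\log\log M)^2))$, whatever its width, depth and input dimension. Kernel gradient descent therefore learns such networks agnostically in time $d\exp(M^{1+o(1)})$. In earlier bounds the power of $M$ in the exponent grows with the depth, or a factor depending on the width appears, and arguments that use only the first layer cannot reduce the power below $2$. The power $1$ is optimal for polynomial approximation, and no statistical query algorithm improves on it. The proof perturbs the hidden layers with Gaussian noise whose variances are unequal and summable, as in trace-class neural network priors, and measures the effect of the noise with an operator seminorm.
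\end{abstract}

\maketitle

\section{Introduction}

Fitting a neural network to data of unknown origin raises a statistical and a computational question: how many examples are needed, and how much time? For networks that are much larger than the sample, useful answers have to be given in terms of the size of the weights rather than their number. This paper is concerned with the second question, in the agnostic model, where nothing is assumed about the joint law of inputs and labels.

The statistical question has been studied in detail. Write $\Lambda$ for the product of the Frobenius norms of the weight matrices, $\varepsilon$ for the accuracy, and $M=\Lambda/\varepsilon$. For a fixed depth, the number of examples needed is polynomial in $M$ and does not depend on the width \citep{nts,magen}. For ReLU networks the dependence on the depth can be removed too \citep{grs}. Recently \citet{shamir} obtained a width-independent bound in terms of spectral norms and stable ranks. None of these results comes with a fast algorithm.

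The main route to distribution-free algorithms is to approximate the target by a polynomial and to learn the polynomial with a kernel method. For a single neuron this takes time $\exp(\widetilde O(M))$, as shown by \citet{sss} for halfspaces with a margin and by \citet{gkkt} for the ReLU. For deep networks one composes approximations of the activations \citep{zlj,gkkt}. Degrees multiply under composition, and so the logarithm of the running time in \citep{gkkt} grows like $\varepsilon^{-D}$ for $D$ hidden layers. Alternatively one can regard the network as a Lipschitz function of its first layer and apply the multivariate Jackson theorem \citep{newman}, as in \citep{ckls}. The exponent is then nearly linear in $1/\varepsilon$, but polynomial in the width of that layer. The width can be traded for higher powers of $M$, though not for a power below $2$: \citet{magen} showed that Lipschitz functions of a Frobenius-bounded layer shatter $\exp(cM^2)$ points. To our knowledge it has remained open, even for two hidden layers of unrestricted width, whether the running time for one neuron can be matched.

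A related idea appears in Bayesian computation. \citet{sell} give the nodes of a layer independent Gaussian parameters whose variances are not equal but form a summable sequence. The resulting \emph{trace-class} prior is defined on networks of infinite width with square-summable weights, and can be used with sampling algorithms that need no retuning as nodes are added. We work on the same parameter space and use similar Gaussian measures for another purpose, namely to smooth a given network. With equal variances the smoothing error would grow with the width. With summable variances it does not, and a suitable rate of decay removes the depth as well.

Several of our ingredients have precedents. The passage from a dual polynomial to an operator, through the grading of an $L^2$ space by degree, is close to the reduction of \citet{belovs} in quantum query complexity. The one-dimensional case of Lemma \ref{lem:lip} is a form of the known logarithmic estimate for Lipschitz functions of operators; see \citet{peller}. The Fourier argument for Lemma \ref{lem:gauss} resembles quantum gradient estimation \citep{jordan}. Composition with little loss appears in robust polynomials \citep{sherstov} and in quantum algorithms for nested expectations \citep{blanchet}. Separating the leading singular directions of a layer from the rest is used for sample complexity bounds in \citep{grs,magen,shamir}.

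We make three contributions.
\begin{itemize}
\item We prove a Jackson theorem for neural networks. The error of best uniform approximation by polynomials of degree $n$ is at most $\Lambda n^{-1+o(1)}$, uniformly over all widths, depths, input dimensions, biases and $1$-Lipschitz activations (Theorem \ref{thm:jackson}). The result extends to networks with bounded spectral norms and stable ranks.
\item We deduce that these networks can be learnt agnostically in time $d\exp(M^{1+o(1)})$, both in regression and in classification with a margin (Theorem \ref{thm:learn}). The algorithm is the one already used for a single neuron. Only its analysis is new.
\item We show that the power $1$ of $M$ cannot be lowered, either for the degree or for statistical query algorithms (Theorem \ref{thm:lower}). Lowering it for general algorithms would give a much faster way to learn noisy parities than any we know of.
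\end{itemize}

Section \ref{sec:problem} defines the networks, explains why the obvious approximations fall short, and recalls the algorithm. Section \ref{sec:smooth} describes the smoothing and states the approximation theorem. Section \ref{sec:learn} applies it to learning, and Section \ref{sec:lower} gives the lower bounds. All proofs are collected in Appendix \ref{app:proofs}.

\subsection{Notation}
The input space is $\X=\{x\in\R^d:\|x\|\le1\}$. We write $\|\cdot\|$ for Euclidean, $\ell^2$ and operator norms, and $\|\cdot\|_F$ for the Frobenius (Hilbert--Schmidt) norm. For a continuous $f:\X\to\R$,
\[
E_n(f)=\min_{\deg p\le n}\ \max_{x\in\X}|f(x)-p(x)|,
\]
where $\deg$ is the total degree. The letters $c$ and $C$ denote positive absolute constants, and $\log$ without a subscript is the natural logarithm.

\section{Problem Formulation}\label{sec:problem}

A network of depth $L$ is a function
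\[
f(x)=W_Lh_{L-1}(x)+b_L\in\R,\qquad h_0(x)=x,\qquad h_l(x)=\zeta_l\big(W_lh_{l-1}(x)+b_l\big).
\]
A hidden layer may have countably many nodes, in which case we require $b_l$ and $h_l(0)$ to lie in $\ell^2$. Given $\Lambda>0$ and $r\ge1$, let $\F(\Lambda,r)$ be the set of networks, of all depths and widths, that satisfy two assumptions.
\begin{enumerate}
\item\label{as:act} Each $\zeta_l$ acts coordinatewise and each of its coordinates is $1$-Lipschitz. Different nodes may have different activations.
\item\label{as:norm} There are $s_1,\dots,s_L>0$ with $\|W_l\|\le s_l$, $\|W_l\|_F\le\sqrt r\,s_l$ and $s_1\cdots s_L=\Lambda$.
\end{enumerate}
The main case is $r=1$, where Assumption \ref{as:norm} says that $\prod_l\|W_l\|_F\le\Lambda$. For larger $r$ the class contains all networks whose spectral norms have product at most $\Lambda$ and whose stable ranks $\|W_l\|_F^2/\|W_l\|^2$ are at most $r$. The size of the biases is not restricted.

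For $M\ge1$ let $N(M,r)$ be the least $n\ge2$ such that $E_n(f)\le\Lambda/M$ for all $d$ and all $f\in\F(\Lambda,r)$. By scaling, it does not depend on $\Lambda$.

\subsection{Two canonical approximations}
A Lipschitz function on an interval is approximated to within $O(1/m)$ by a polynomial of degree $m$. Substituting such polynomials for the activations gives a polynomial of degree $m^{L-1}$, and $m$ has to be at least of order $M$. This is useless for large $L$, and already gives $M^2$ for two hidden layers.

The second approach ignores all layers but the first. For $r=1$, the matrix $W_1/s_1$ has at most $M^2$ singular values above $1/M$, so $f$ is within $\Lambda/M$ of a Lipschitz function of $M^2$ coordinates. The theorem of \citet{newman} then gives $N(M,1)=O(M^3)$. Smoothing the input with Gaussian noise improves this to $M^2$ up to logarithms, which is the case $K=1$ of Theorem \ref{thm:jackson} below. By the shattering result of \citep{magen}, a learning algorithm that does better has to use the structure of the later layers.

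\subsection{Gradient descent on a Hilbert space}\label{sec:sgd}
Let $\mathcal H_\K$ be the reproducing kernel Hilbert space of $\K(x,x')=e^{\langle x,x'\rangle}$ on $\X$. In multi-index notation its norm is
\[
\Big\|\sum_\alpha q_\alpha x^\alpha\Big\|_\K^2=\sum_\alpha\alpha!\,q_\alpha^2,
\]
and this norm is invariant under rotations. Let $\ell(t,y)$ be a loss that is convex and $1$-Lipschitz in $t$. For a random pair $(x,y)$ with $x\in\X$ and $\E|\ell(0,y)|<\infty$, put $\mathcal L(u)=\E\,\ell(u(x),y)$.

Algorithm \ref{alg:sgd} in Appendix \ref{app:alg} is stochastic gradient descent in $\mathcal H_\K$. It uses $T$ independent examples and $O(dT^2)$ operations. With step size $B/\sqrt{eT}$, its output $\bar u$ satisfies the standard bound \citep{zinkevich}
\begin{equation}\label{eq:sgd}
\E\,\mathcal L(\bar u)\le\mathcal L(q)+B\sqrt{e/T}\qquad\text{whenever }\|q\|_\K\le B.
\end{equation}
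The task is thus to find, near every network, a function of small norm. The logarithm of this norm will be essentially the degree.

\section{Trace-Class Smoothing of Neural Networks}\label{sec:smooth}

The degree is a poor quantity to follow through a network because it multiplies from layer to layer. We replace it by a seminorm which controls $E_n$ and which an activation increases only by a logarithmic factor.

Let $\mu$ be a probability measure on $\X$ and $U$ a unitary operator on the complex space $L^2(\mu)$. For a bounded measurable function $g$, let $\mathsf M_g$ be multiplication by $g$, and define
\begin{equation}\label{eq:omega}
\omega(g)=\|\mathsf M_gU-U\mathsf M_g\|=\|\mathsf M_g-U\mathsf M_gU^*\|.
\end{equation}
This is a seminorm, and $\omega(g)\le2\sup|g|$. Given $f$ and $n$, we look for $\mu$ and $U$ with two properties.
\begin{enumerate}\setcounter{enumi}{2}
\item\label{pr:dual} $2E_n(f)\le\omega(f)$.
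\item\label{pr:lin} $\omega(\langle w,\cdot\rangle)\le2\pi\|w\|/n$ for all $w\in\R^d$.
\end{enumerate}

\begin{lem}\label{lem:dual}
For every continuous $f:\X\to\R$ and every $n\ge1$ there are $\mu$ and $U$ with Properties \ref{pr:dual} and \ref{pr:lin}.
\end{lem}

The next two lemmas hold for any $\mu$ and $U$. In both, $a:\X\to\R^m$ is continuous, $\Sigma$ is a positive definite $m\times m$ matrix, and
\[
\xi\sim\mathcal N(0,\Sigma),\qquad\nu\sim\mathcal N(0,\Sigma^{-1}).
\]

\begin{lem}\label{lem:gauss}
Let $G:\R^m\to\R$ be bounded and measurable, and let $\bar G(z)=\E\,G(z+\xi)$. Then
\[
\omega(\bar G\circ a)\le\sup|G|\,\big(\E\,\omega(\langle\nu,a\rangle)^2\big)^{1/2}.
\]
\end{lem}

Applying this at $\log_2n$ different scales gives a chain rule for Lipschitz functions.

\begin{lem}\label{lem:lip}
Let $n\ge2$. Let $F:\R^m\to\R$ be $1$-Lipschitz for a norm $\|\cdot\|_*$, with $|F\circ a|\le R$ on $\X$. Suppose that $\Delta,\Omega>0$ satisfy
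\[
\E\|\xi\|_*\le\Delta,\qquad\E\,\omega(\langle\nu,a\rangle)^2\le\Omega^2,\qquad\Delta\Omega\ge2R/n.
\]
Then $\omega(F\circ a)\le5\Delta\Omega\log_2n$.
\end{lem}

The dimension $m$ does not appear in the conclusion. What matters is the total size $\Delta$ of the noise, and the seminorm of one random linear combination of the coordinates of $a$. The covariance is at our disposal, and we choose it in two ways.

First, a node with incoming weights $w_j$ receives noise with variance proportional to $\|w_j\|^2$. These variances are summable over a layer of any width. As a result each layer increases the seminorm by a factor of only $O(\sqrt r\log n)$. This already settles the problem for a fixed depth.

Second, we apply Lemma \ref{lem:lip} once to everything that follows layer $K$. In each of the first $K$ layers we perturb only the leading singular directions. Few directions are needed in layer $K$. Many more are needed in earlier layers, but their noise is strongly damped before it reaches layer $K$. The variances seen there decay fast enough for their sum to be controlled, and the cost is a factor $n^{2^{-K}}$. Our main result combines the two choices.

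\begin{thm}\label{thm:jackson}
Let $f\in\F(\Lambda,r)$ and $n\ge2$. For every integer $K\ge1$,
\begin{equation}\label{eq:main}
E_n(f)\le14\,\Lambda\,r^{(K+1)/2}\,(5\log_2n)^K\,n^{-1+2^{-K}}.
\end{equation}
If $f$ has depth $L$, then also
\begin{equation}\label{eq:fixed}
E_n(f)\le\pi\Lambda\,(5\sqrt r\log_2n)^{L-1}\,n^{-1}.
\end{equation}
\end{thm}

The integer $K$ is a free parameter, unrelated to the depth of $f$. Taking $K$ of order $\log\log n$, or constant, gives the following bounds on the degree.

\begin{cor}\label{cor:degree}
For $M\ge16$,
\[
N(M,1)\le M\exp\big(C(\log\log M)^2\big).
\]
For every $\eta\in(0,1]$ there is a constant $C_\eta$ such that $N(M,r)\le C_\eta\,r^{\log_2(16/\eta)}M^{1+\eta}$ for all $M,r\ge1$.
\end{cor}

The proofs are given in Appendices \ref{pf:dual}--\ref{pf:cor}.

\subsection{Illustrative examples}
Weight decay bounds the sum $\sum_l\|W_l\|_F^2$ by some $R$. By the inequality of arithmetic and geometric means, $\prod_l\|W_l\|_F\le(R/L)^{L/2}\le e^{R/(2e)}$. A single value of $\Lambda$ therefore covers all depths at once. Draws from the trace-class prior of \citep{sell}, with decay exponent $\alpha>1$, have square-summable weights almost surely, so Theorem \ref{thm:jackson} applies to each of them.

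The theorem also limits the power of networks as statistical tests. If two probability measures on $\X$ have the same moments up to order $n$, then the means of $f$ under them differ by at most $2E_n(f)$. For $r=1$ this is $\Lambda n^{-1+o(1)}$, in every dimension.

\section{Agnostic Learning of Deep Networks}\label{sec:learn}

\subsection{Setup}
The learner sees independent copies of a pair $(x,y)$ with an arbitrary law on $\X\times\R$, and may return any function. In \emph{regression} it competes with the networks in $\F(\Lambda,r)$ that satisfy $|f(0)|\le\Lambda$, under a loss as in Section \ref{sec:sgd}.

In \emph{classification} we have $y\in\{-1,1\}$, and the learner competes with the margin error
\[
\mathrm{opt}_\rho=\inf_{f\in\F(\Lambda,r)}\mathbb P\big(yf(x)\le\rho\big).
\]
As in \citep{sss}, a real function $u$ is used as a classifier by clipping $u(x)$ to $[-1,1]$ and predicting a random sign with that mean. Its error probability $\mathrm{err}(u)$ is at most $\E|u(x)-y|/2$.

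\subsection{From degree to running time}
A bounded polynomial in few variables has a controlled norm.

\begin{lem}\label{lem:norm}
Let $q$ be a polynomial of degree at most $n$, where $n\ge1$, that depends only on the orthogonal projection of $x$ onto a subspace of dimension at most $k$. If $|q|\le1$ on $\X$, then $\|q\|_\K^2\le(n+1)\big(6(k+2n)\big)^n$.
\end{lem}

Since the first layer has a bounded Frobenius norm, we may take $k$ of order $rM^2$. Together with \eqref{eq:sgd} this gives the learning guarantee.

\begin{thm}\label{thm:learn}
Let $M\ge1$ and let $n$ be any integer with $n\ge N(4M,r)$. The number of steps and the step size of Algorithm \ref{alg:sgd} can be chosen, independently of $d$ and of the distribution, so that the following hold.

\emph{(a) Regression.} If $\varepsilon=\Lambda/M$, then $\log T\le Cn\log(nrM)$ and
\[
\E\,\mathcal L(\bar u)\le\inf\{\mathcal L(f):f\in\F(\Lambda,r),\ |f(0)|\le\Lambda\}+\varepsilon.
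\]

\emph{(b) Classification.} If $\rho=\Lambda/M$, $\varepsilon\in(0,1/2)$, and $J$ is the least odd integer with $J\ge18\log(2/\varepsilon)$, then $\log T\le CnJ\log(nJrM)$ and
\[
\E\,\mathrm{err}(\bar u)\le\mathrm{opt}_\rho+\varepsilon.
\]
\end{thm}

The proofs are in Appendices \ref{pf:norm} and \ref{pf:learn}. For $r=1$ and $M\ge16$, Corollary \ref{cor:degree} bounds the running time in (a), and in (b) with $\varepsilon$ fixed, by
\[
d\,\exp\Big(M\,e^{O((\log\log M)^2)}\Big).
\]
For every other fixed $r$ it is still $d\exp(M^{1+o(1)})$.

\section{Lower Bounds}\label{sec:lower}

This section shows that a single neuron already forces the power $1$ of $M$. Recall that a \emph{statistical query} algorithm \citep{kearns} sees no examples. It submits functions $\phi(x,y)$ with values in $[-1,1]$, and is told $\E\phi(x,y)$ up to an additive error called the tolerance. Part (a) below is Bernstein's theorem. Part (b) is the parity lower bound of \citep{kearns,blum}, transferred to our normalisation.

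\begin{thm}\label{thm:lower}
\emph{(a)} The ReLU neuron $f(x)=\Lambda\max(x_1,0)$ has $E_n(f)\ge c\Lambda/n$. Hence $N(M,r)\ge cM$.

\emph{(b)} Let $M\ge40$, $\Lambda=M/2$ and $d=\lfloor M/\pi\rfloor$. Consider a randomised statistical query algorithm that makes at most $2^{d/4}$ queries, each of tolerance at least $2^{-d/4}$. There are a neuron $f(x)=\cos(\langle w,x\rangle+b)$ in $\F(\Lambda,1)$, a distribution with $y=f(x)\in\{-1,1\}$, and valid answers to the queries, for which the output $u$ satisfies
\[
\E|u(x)-y|>1/2\qquad\text{and}\qquad\E\,\mathrm{err}(u)>1/4.
\]
\end{thm}

In (b) the best network has zero absolute loss and $\mathrm{opt}_{1/2}=0$. Both guarantees of Theorem \ref{thm:learn} therefore require $\exp(\Omega(M))$ queries or a tolerance $\exp(-\Omega(M))$. The proof is in Appendix \ref{pf:lower}.

The same construction applies to arbitrary algorithms. We show there that achieving Theorem \ref{thm:learn}(b), with $r=1$ and $\varepsilon=1/8$, in time $\mathrm{poly}(d)\exp(O(M^{1-\eta}))$ for some $\eta\in(0,1)$ would solve learning parity with noise on $d$ bits in time $\exp(O(d^{1-\eta}))$. For comparison, the algorithm of \citet{bkw} takes time $\exp(O(d/\log d))$.

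\section{Conclusion and Outlook}

For networks with a bounded product of Frobenius norms, the degree of uniform approximation is $M^{1+o(1)}$ whatever the architecture, and agnostic learning is possible in time $d\exp(M^{1+o(1)})$. Width and depth thus affect the exponent by at most a factor $M^{o(1)}$. Gaussian noise with summable variances, similar to that in trace-class priors, is what keeps both out of the estimate.

Some questions remain. Can the factor $\exp(O((\log\log M)^2))$ be reduced to a power of $\log M$? By \eqref{eq:fixed} it can for each fixed depth. Our computational lower bound uses a cosine activation, and for ReLU networks alone we have shown only that the degree is optimal. Is there a faster algorithm for them that avoids polynomials? Finally, Algorithm \ref{alg:sgd} uses a fresh example in every step. It would be useful to obtain the same running time from a sample of size polynomial in $M$.

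\appendix

\section{Kernel Gradient Descent}\label{app:alg}

\begin{algorithm}[ht!]
\caption{}\label{alg:sgd}
\begin{algorithmic}[1]
\Procedure{KernelDescent}{$T,\gamma$}\Comment{Number of steps, step size}
\State $u_1\gets0$
\For{$t=1,\dots,T$}
\State draw a new example $(x_t,y_t)$
\State $g_t\gets$ a subgradient of $\ell(\cdot,y_t)$ at $u_t(x_t)$
\State $u_{t+1}\gets u_t-\gamma g_t\K(x_t,\cdot)$\Comment{Store $x_t$ and $g_t$}
\EndFor
\State \Return $\bar u=(u_1+\dots+u_T)/T$
\EndProcedure
\end{algorithmic}
\end{algorithm}

Convexity, $|g_t|\le1$ and $\K(x_t,x_t)\le e$ give
\[
\|u_{t+1}-q\|_\K^2\le\|u_t-q\|_\K^2-2\gamma\big(\ell(u_t(x_t),y_t)-\ell(q(x_t),y_t)\big)+\gamma^2e.
\]
Sum over $t$, take expectations, and use convexity once more. This yields $\E\mathcal L(\bar u)\le\mathcal L(q)+\|q\|_\K^2/(2\gamma T)+\gamma e/2$, and hence \eqref{eq:sgd}.

\section{Proofs}\label{app:proofs}

We first put networks into a normal form. Let $f\in\F(\Lambda,r)$, $S_l=s_1\cdots s_l$ and $\beta_l=W_lh_{l-1}(0)+b_l$. Replace $W_l$ by $W_l/s_l$, replace $h_l(x)$ by $(h_l(x)-h_l(0))/S_l$, and replace the activation of node $j$ in layer $l$ by
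\[
t\mapsto\frac{\zeta_{l,j}(\beta_{l,j}+S_lt)-\zeta_{l,j}(\beta_{l,j})}{S_l}.
\]
The new network has no biases and computes $(f-f(0))/\Lambda$. Its activations are $1$-Lipschitz and vanish at $0$. We say that it is \emph{normalised}. With $z_l$ denoting the pre-activations, it satisfies
\begin{equation}\label{eq:normal}
z_l=W_lh_{l-1},\quad h_l=\zeta_l(z_l),\quad\|W_l\|\le1,\quad\|W_l\|_F^2\le r,\quad\|h_l(x)\|\le1\text{ on }\X.
\end{equation}
Appending layers with one node, weight $1$ and the identity activation changes neither the function nor \eqref{eq:normal}. So for every $K\ge1$ a normalised network can be written as $F(z_K(x))$, where $F$ is $1$-Lipschitz and $F(0)=0$.

\subsection{Proof of Lemma \ref{lem:dual}}\label{pf:dual}
If $E_n(f)=0$, take any $\mu$ and let $U$ be the identity. Otherwise the Hahn--Banach and Riesz theorems give a real signed measure on $\X$ of total variation $1$ that annihilates all polynomials of degree at most $n$ and integrates $f$ to $E_n(f)$. Write it as $v\mu$, where $\mu$ is a probability measure and $v$ takes the values $\pm1$.

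For $0\le k\le n$, let $\mathcal P_k\subset L^2(\mu)$ be the span of the polynomials of degree at most $k$. Let $Q_0,\dots,Q_{n+1}$ be the orthogonal projections onto
\[
\mathcal P_0,\quad\mathcal P_1\ominus\mathcal P_0,\quad\dots,\quad\mathcal P_n\ominus\mathcal P_{n-1},\quad\mathcal P_n^\perp.
\]
Put $\theta=\pi/(n+1)$ and $U=\sum_{k=0}^{n+1}e^{ik\theta}Q_k$. Then $U^*1=1$, and $U^*v=-v$ because $v\in\mathcal P_n^\perp$. The functions $1$ and $v$ are unit vectors, so
\[
\omega(f)\ge\big|\langle v,(\mathsf M_f-U\mathsf M_fU^*)1\rangle\big|=2|\langle v,f\rangle|=2E_n(f).
\]
This is Property \ref{pr:dual}.

Now let $X$ be multiplication by $\langle w,\cdot\rangle$. It is self-adjoint, has norm at most $\|w\|$, and maps $\mathcal P_k$ into $\mathcal P_{k+1}$ for $k<n$. Hence $Q_jXQ_k=0$ when $|j-k|\ge2$. Put $X_+=\sum_kQ_{k+1}XQ_k$. The summands have mutually orthogonal domains and mutually orthogonal ranges, so $\|X_+\|\le\|w\|$. Since
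\[
UXU^*-X=(e^{i\theta}-1)X_++(e^{-i\theta}-1)X_+^*,
\]
we obtain $\omega(\langle w,\cdot\rangle)\le2\theta\|w\|$. This implies Property \ref{pr:lin}.\qed

\subsection{Proof of Lemma \ref{lem:gauss}}
Let $\psi$ be the square root of the density of $\xi$, and let $H=L^2(\mu)$. Define $V:H\to L^2(\R^m;H)$ by
\[
(Vu)(z)=\psi(z-a(\cdot))\,u(\cdot).
\]
Then $V$ is an isometry. If $G$ acts on $L^2(\R^m;H)$ by multiplication in $z$, then $V^*GV=\mathsf M_{\bar G\circ a}$.

Let $\widetilde U$ apply $U$ for each $z$. It commutes with $G$. With $Z=VU-\widetilde UV$ we have $UZ^*\widetilde U=V^*\widetilde U-UV^*$, and therefore
\[
V^*GVU-UV^*GV=V^*GZ+UZ^*\widetilde UGV.
\]
It follows that
\begin{equation}\label{eq:Z}
\omega(\bar G\circ a)\le2\sup|G|\,\|Z\|.
\end{equation}

To bound $\|Z\|$, take the unitary Fourier transform in $z$, which commutes with $\widetilde U$. The transform of $Vu$ at the frequency $\varpi$ is $\widehat\psi(\varpi)e^{-i\langle\varpi,a\rangle}u$. Moreover $|\widehat\psi|^2$ is the density of $\mathcal N(0,\Sigma^{-1}/4)$, which is the law of $\nu/2$. By Plancherel's theorem,
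\[
\|Zu\|^2\le\|u\|^2\,\E\,\omega\big(e^{-i\langle\nu,a\rangle/2}\big)^2.
\]
For bounded self-adjoint operators $X$ and $Y$, differentiating $t\mapsto e^{itX}e^{i(1-t)Y}$ shows that $\|e^{iX}-e^{iY}\|\le\|X-Y\|$. Taking $X=\mathsf M_g$ and $Y=U\mathsf M_gU^*$ gives $\omega(e^{ig})\le\omega(g)$ for real $g$. Thus $\|Z\|^2\le\frac14\E\,\omega(\langle\nu,a\rangle)^2$, and \eqref{eq:Z} completes the proof.\qed

\subsection{Proof of Lemma \ref{lem:lip}}
Clipping $F$ to $[-R,R]$ changes neither $F\circ a$ nor the Lipschitz property, so we may assume that $|F|\le R$. Put $F_t(z)=\E F(z+t\xi)$. Then $\sup|F_t-F|\le t\Delta$.

Let $J=\lfloor\log_2n\rfloor$ and $t_j=2^j\Omega$, and write
\[
F=(F-F_{t_0})+\sum_{j=0}^{J-1}(F_{t_j}-F_{t_{j+1}})+F_{t_J}.
\]
The first term satisfies $\omega((F-F_{t_0})\circ a)\le2t_0\Delta=2\Delta\Omega$.

For the middle terms, note that $F_t-F_{2t}$ is the smoothing of $F-F_{\sqrt3t}$ by noise of covariance $t^2\Sigma$. Lemma \ref{lem:gauss} with this covariance gives
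\[
\omega\big((F_t-F_{2t})\circ a\big)\le\sqrt3\,t\Delta\cdot\Omega/t=\sqrt3\,\Delta\Omega.
\]
For the last term, the same lemma gives
\[
\omega(F_{t_J}\circ a)\le R\Omega/t_J=2^{-J}R\le2R/n\le\Delta\Omega.
\]
The total is at most $(3+\sqrt3\log_2n)\Delta\Omega\le5\Delta\Omega\log_2n$.\qed

\subsection{Proof of Theorem \ref{thm:jackson}}
We may assume that $f$ is normalised, so that $\Lambda=1$. Take $\mu$ and $U$ from Lemma \ref{lem:dual}, and put
\[
\lambda=5\log_2n,\qquad c_l=\frac{2\pi}n(\lambda\sqrt r)^l.
\]

\emph{Step 1: smoothing the nodes.} We claim that for every $l\ge0$ and every square-summable $w$,
\begin{equation}\label{eq:layer}
\omega(\langle w,h_l\rangle)\le c_l\|w\|.
\end{equation}
For $l=0$ this is Property \ref{pr:lin}. Suppose that it holds for $l-1$, and let $W_{l,j}$ be row $j$ of $W_l$. If this row is zero, then $h_{l,j}=0$. Otherwise apply Lemma \ref{lem:lip} with $m=1$, $a=z_{l,j}$, $F=\zeta_{l,j}$ and the variance $\Sigma=\|W_{l,j}\|^2$. We may take $R=\Delta=\|W_{l,j}\|$ and, by the induction hypothesis, $\Omega=c_{l-1}$. The condition $\Delta\Omega\ge2R/n$ holds because $c_{l-1}\ge2\pi/n$. Hence
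\[
\omega(h_{l,j})\le\lambda c_{l-1}\|W_{l,j}\|.
\]
The series $\sum_jw_jh_{l,j}$ converges uniformly on $\X$, since $|h_{l,j}|\le\|W_{l,j}\|$ and these norms are square-summable. By the Cauchy--Schwarz inequality,
\[
\omega(\langle w,h_l\rangle)\le\lambda c_{l-1}\sum_j|w_j|\,\|W_{l,j}\|\le\lambda c_{l-1}\sqrt r\,\|w\|.
\]
This proves \eqref{eq:layer}. If $f$ has depth $L$, then $2E_n(f)\le\omega(f)\le c_{L-1}$, which is \eqref{eq:fixed}.

\emph{Step 2: reduction to the leading directions.} Fix $K$ and write $f=F(z_K)$ as at the start of this appendix. Put
\[
A=n^{2^{-K}},\qquad\tau_l=A^{-2^{K-l}}\quad(1\le l\le K),\qquad\kappa_l=\prod_{j=l+1}^K\tau_j\quad(0\le l\le K).
\]
Since $\sum_{j>l}2^{K-j}=2^{K-l}-1$, we have
\begin{equation}\label{eq:kappa}
\kappa_l=A\tau_l\quad(1\le l\le K),\qquad\kappa_0=A/n\le1.
\end{equation}
Let $\mathcal E_l$ be the span of the left singular vectors of $W_l$ whose singular values exceed $\tau_l$. Let $P_l$ be the orthogonal projection onto $\mathcal E_l$, and let $W_l^\perp=(I-P_l)W_l$. Then
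\begin{equation}\label{eq:rank}
\dim\mathcal E_l\le r/\tau_l^2,\qquad\|W_l^\perp\|\le\tau_l.
\end{equation}
Put $a_l(x)=P_lz_l(x)$ and $a=(a_1,\dots,a_K)$. This is a continuous map into the finite-dimensional space $\mathcal E=\mathcal E_1\oplus\dots\oplus\mathcal E_K$, and
\[
z_l=a_l+W_l^\perp h_{l-1}.
\]

Define $\Phi:\mathcal E\to\R$ by running this recursion without the input. That is, for $e=(e_1,\dots,e_K)$ let
\[
\hat z_1=e_1,\qquad\hat z_l=e_l+W_l^\perp\zeta_{l-1}(\hat z_{l-1})\quad(2\le l\le K),\qquad\Phi(e)=F(\hat z_K).
\]
By \eqref{eq:rank} and induction, $\Phi$ is $1$-Lipschitz for the norm
\[
\|e\|_*=\sum_{l=1}^K\kappa_l\|e_l\|.
\]
When $e=a(x)$ we have $\|z_1-\hat z_1\|=\|W_1^\perp x\|\le\tau_1$ and $\|z_l-\hat z_l\|\le\tau_l\|z_{l-1}-\hat z_{l-1}\|$. Consequently
\begin{equation}\label{eq:surrogate}
\sup_\X|f-\Phi\circ a|\le\kappa_0=A/n,\qquad\sup_\X|\Phi\circ a|\le2.
\end{equation}

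\emph{Step 3: smoothing the leading directions.} If $\mathcal E=\{0\}$, then $\Phi\circ a$ is constant and its seminorm vanishes. Otherwise let $\Sigma$ act on $\mathcal E_l$ as $4^{l-K}$ times the identity, and let $\xi$ and $\nu$ be the associated Gaussian vectors. By \eqref{eq:kappa} and \eqref{eq:rank},
\[
\E\|\xi\|_*\le\sum_{l=1}^K\kappa_l\,2^{l-K}\sqrt{\dim\mathcal E_l}\le A\sqrt r\sum_{l=1}^K2^{l-K}\le2A\sqrt r=:\Delta.
\]
Next,
\[
\langle\nu,a\rangle=\sum_{l=1}^K\langle W_l^\top\nu_l,h_{l-1}\rangle.
\]
Each $W_l^\top\nu_l$ is a Gaussian weight vector whose covariance has trace $4^{K-l}\|P_lW_l\|_F^2\le4^{K-l}r$. By \eqref{eq:layer} and Minkowski's inequality,
\[
\big(\E\,\omega(\langle\nu,a\rangle)^2\big)^{1/2}\le\sqrt r\sum_{l=1}^K2^{K-l}c_{l-1}\le2\sqrt r\,c_{K-1}=:\Omega,
\]
where we used $c_l/c_{l-1}=\lambda\sqrt r\ge5$.

We have $\Delta\Omega=4Arc_{K-1}\ge8\pi/n$, so Lemma \ref{lem:lip} applies with $R=2$. It gives
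\[
\omega(\Phi\circ a)\le4\lambda Arc_{K-1}=8\pi\lambda^Kr^{(K+1)/2}A/n.
\]
Property \ref{pr:dual} and \eqref{eq:surrogate} now yield
\[
E_n(f)\le\tfrac12\omega(f-\Phi\circ a)+\tfrac12\omega(\Phi\circ a)\le\big(1+4\pi\lambda^Kr^{(K+1)/2}\big)\frac An.
\]
Since $1+4\pi<14$, this proves \eqref{eq:main}.\qed

\subsection{Proof of Corollary \ref{cor:degree}}\label{pf:cor}
Let $r=1$ and $n\ge16$, and take $K=\lceil\log_2\log_2n\rceil$. Then $n^{2^{-K}}\le2$, and \eqref{eq:main} gives
\[
E_n(f)\le28\Lambda(5\log_2n)^K/n\le\Lambda\exp\big(C_0(\log\log n)^2\big)/n
\]
for an absolute constant $C_0$. Take $n=\lceil M\exp(4C_0(\log\log M)^2)\rceil$. For large $M$ we have $n\le M^2$, hence $\log\log n\le2\log\log M$ and $E_n(f)\le\Lambda/M$. The remaining bounded range of $M$ is covered by increasing $C$.

For the second claim take $K=\lceil\log_2(4/\eta)\rceil$. Then $2^{-K}\le\eta/4$, and $14(5\log_2n)^K\le C_\eta'n^{\eta/4}$ for all $n\ge2$ and some $C_\eta'\ge2$. Therefore
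\[
E_n(f)\le C_\eta'\Lambda r^{(K+1)/2}n^{-1+\eta/2}.
\]
Since $(1+\eta)(1-\eta/2)\ge1$, it suffices that $n\ge(C_\eta'r^{(K+1)/2}M)^{1+\eta}$. The power of $r$ here is at most $K+1\le\log_2(16/\eta)$.\qed

\subsection{Proof of Lemma \ref{lem:norm}}\label{pf:norm}
After a rotation, $q$ is a polynomial in $k'\le k$ coordinates. Write $q=\sum_{j\le n}q_j$ with $q_j$ homogeneous of degree $j$.

We use Bernstein's inequality \citep[Chapter 4]{devore}. It states that a univariate polynomial of degree at most $n$ that is bounded by $1$ on $[-1,1]$ is bounded by $\varrho^n$ inside the ellipse with foci $\pm1$ whose semi-axes sum to $\varrho$. For $\varrho=1+\sqrt2$ this ellipse contains the unit disc. Applying Cauchy's estimate to $t\mapsto q(tx)$ for unit vectors $x$, we obtain
\[
q_j(x)^2\le(1+\sqrt2)^{2n}\|x\|^{2j}\le6^n\|x\|^{2j}\qquad\text{for all }x\in\R^{k'}.
\]
Let $\xi$ be a standard Gaussian vector in $\R^{k'}$. Each monomial $x^\alpha$ equals the Hermite polynomial $\mathrm{He}_\alpha$ plus terms of lower degree. The $\mathrm{He}_\alpha(\xi)$ are orthogonal, with second moments $\alpha!$. Hence
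\[
\|q_j\|_\K^2\le\E\,q_j(\xi)^2\le6^n\,\E\|\xi\|^{2j}=6^nk'(k'+2)\cdots(k'+2j-2)\le\big(6(k+2n)\big)^n.
\]
Summing over $j$ proves the lemma.\qed

\subsection{Proof of Theorem \ref{thm:learn}}\label{pf:learn}
Let $f\in\F(\Lambda,r)$. Let $P$ be the orthogonal projection onto the right singular vectors of the normalised first layer whose singular values exceed $1/(4M)$. Its rank is at most $k=16rM^2$, and $|f(x)-f(Px)|\le\Lambda/(4M)$ on $\X$. Let $p$ be a best approximation to $f$ of degree at most $n$, and put $q(x)=p(Px)$. Then
\begin{equation}\label{eq:q}
\deg q\le n,\qquad q\text{ depends on at most }k\text{ directions},\qquad\sup_\X|q-f|\le\frac\Lambda{2M}.
\end{equation}

(a) If $|f(0)|\le\Lambda$, then $|f|\le2\Lambda$ and $|q|\le3\Lambda$ on $\X$. By Lemma \ref{lem:norm}, $\|q\|_\K\le B$, where
\[
B^2=9\Lambda^2(n+1)\big(6(k+2n)\big)^n.
\]
Also $\mathcal L(q)\le\mathcal L(f)+\varepsilon/2$. Take $T=\lceil4eB^2/\varepsilon^2\rceil$. Then \eqref{eq:sgd} gives $\E\mathcal L(\bar u)\le\mathcal L(f)+\varepsilon$, and $\log T\le Cn\log(nrM)$. Neither $B$ nor $T$ depends on $f$, so we may take the infimum over $f$.

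(b) Let $g$ be $f/\rho$ clipped to $[-1,1]$. Clipping is one more $1$-Lipschitz activation, so $g\in\F(M,r)$. Applying \eqref{eq:q} to $g$ gives a polynomial $q$ with $\sup|q-g|\le1/2$. Thus $|q|\le3/2$ on $\X$, and $yq(x)\ge1/2$ whenever $yf(x)>\rho$.

For $|t|\le3/2$, let $\Psi(t)$ be the expected sign of a sum of $J$ independent $\pm1$ variables with mean $2t/3$. This is an odd polynomial of degree at most $J$, bounded by $1$ on that interval. By Hoeffding's inequality, $\Psi(t)\ge1-2e^{-J/18}\ge1-\varepsilon$ for $1/2\le t\le3/2$. With the loss $\ell(t,y)=|t-y|/2$ it follows that
\[
\mathcal L(\Psi\circ q)\le\mathbb P(yf(x)\le\rho)+\varepsilon/2.
\]
By Lemma \ref{lem:norm}, $\|\Psi\circ q\|_\K^2\le B^2$, where now $B^2=(nJ+1)(6(k+2nJ))^{nJ}$. Take $T=\lceil4eB^2/\varepsilon^2\rceil$, so that $\log T\le CnJ\log(nJrM)$. The claim follows from \eqref{eq:sgd} and $\mathrm{err}(\bar u)\le\mathcal L(\bar u)$.\qed

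\subsection{Proof of Theorem \ref{thm:lower}}\label{pf:lower}
(a) Restrict to the first coordinate axis and write $\max(t,0)=(t+|t|)/2$. \citet{bernstein} proved that the error of best approximation of $|t|$ on $[-1,1]$ by polynomials of degree $n$ is at least $c/n$.

(b) Note that $d\ge12$. Let $z$ be uniform on $\{-1,1\}^d$ and put $x=z/\sqrt d$. For $S\subset\{1,\dots,d\}$ let
\[
y=\chi_S(z)=\prod_{i\in S}z_i=\cos\Big(\frac\pi2\sum_{i\in S}(1-z_i)\Big).
\]
This is a cosine neuron in $x$ with $\|w\|\le\pi d/2\le\Lambda$ and output weight $1$.

Write a query as $\phi=\phi_0(z)+y\phi_1(z)$, where $|\phi_1|\le1$. Its mean is $\E\phi_0+\widehat{\phi_1}(S)$, with $\widehat{\phi_1}(S)=\E[\phi_1\chi_S]$. Let the oracle answer $\E\phi_0$ whenever this is valid, and exactly otherwise.

Fix the random seed of the algorithm, and consider the run in which every answer is $\E\phi_0$. Let $u_0$ be its output, clipped to $[-1,1]$. By Parseval's identity, each query in this run has $|\widehat{\phi_1}(S)|>2^{-d/4}$ for at most $2^{d/2}$ sets $S$. So for all but a fraction $2^{-d/4}$ of the sets $S$, this is the actual run. For those sets the loss of the clipped output is $\E|u_0-y|=1-\widehat{u_0}(S)$. The average of $|\widehat{u_0}(S)|$ over all $S$ is at most $2^{-d/2}$, again by Parseval's identity. The loss of the clipped output, averaged over $S$, is therefore at least
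\[
1-2^{-d/4}-2^{-d/2}>1/2.
\]
Averaging over the seed, we find one $S$ for which the expected loss exceeds $1/2$. Clipping can only reduce the absolute loss, and the classification error is half the loss of the clipped output. This proves (b).\qed

\medskip
Finally we justify the remark on noisy parities. Flip each label above independently with probability $1/8$. Then $\mathrm{opt}_{1/2}\le1/8$ for $M=\pi d$ and $\Lambda=M/2$. A classifier that disagrees with $\chi_S$ with probability $\delta$ has error $1/8+3\delta/4$. The guarantee of Theorem \ref{thm:learn}(b) with $\varepsilon=1/8$ thus gives $\E\delta\le1/6$, and so $\delta<1/5$ with probability at least $1/6$.

On this event, evaluate the classifier at a uniform $z$ and at $z$ with coordinate $i$ flipped. The two predictions differ exactly when $i\in S$, except with probability at most $2/5$. Majority votes over $O(\log d)$ such trials for each $i$ recover $S$ with high probability.

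\end{document}
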